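\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\su}{\mathsf u}
\newcommand{\hh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Lattice Approximations of the Reflected Stochastic Heat Equation in Dimension Two and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: In one space dimension, lattice approximations of the stochastic heat equation with reflection converge to the equation of Nualart and Pardoux. We determine their limit in every dimension $d\geq2$, for additive space-time white noise on the torus. The wall lifts the solution to a diverging height. For $d=2$ the recentred solution converges to the dynamical Liouville equation at its critical coupling, started from $-\infty$. For $d\geq3$ it converges to a linear stochastic heat equation with damping $-U/t$. We also find, up to $o(1)$, the mean height of a harmonic interface over $\Z^d$ released from a hard wall.

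\section{Introduction}

Let $\dot W$ be a space-time white noise and $\sigma>0$. The stochastic heat equation with reflection asks for a random field $u$ and a random measure $\eta$ such that
\begin{equation}\label{spde}
\partial_tu=\Delta u+\sigma\dot W+\eta,\qquad u\geq0,\quad \eta\geq0,\quad \int u\,d\eta=0 .
\end{equation}
In one space dimension it was solved by Nualart and Pardoux \cite{NP}; see \cite{DP} for multiplicative noise. Funaki and Olla \cite{FO} derived it from the equilibrium fluctuations of an interface above a wall. Zhang \cite{Z2} proved that its finite difference approximations, which are systems of reflecting SDEs, converge uniformly to the solution. Other one-dimensional models are treated in \cite{LLTZ}, \cite{FL}.

For $d\geq2$ the noise is too rough for (\ref{spde}) to have a direct meaning. The lattice systems still make sense. They are the Langevin dynamics of a harmonic interface above a hard wall, and $d=2$ is the physical case. Deuschel and Nishikawa \cite{DN} found the leading term of the height at time $s$, which is of order $\log s$ for $d=2$ and $\sqrt{\log s}$ for $d\geq3$. For the corresponding equilibrium problem see \cite{BDZ}, \cite{BDG} and the recent paper \cite{FLW}. To our knowledge, no scaling limit of these dynamics has been identified.

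\vskip 0.3cm
We identify the limit in all dimensions $d\geq2$. The wall stays at zero and no parameter is tuned. As the mesh $1/n$ tends to zero, the solution minus a diverging deterministic height converges to the solution of
\begin{align}
\partial_tU&=\Delta U+\lambda:\!e^{-2U}\!:+\sqrt{4\pi}\,\dot W&&(d=2),\label{lim2}\\
\partial_tU&=\Delta U-U/t+\sqrt2\,\dot W&&(d\geq3).\label{lim3}
\end{align}
Here $:\!e^{-2U}\!:$ is the critical Gaussian multiplicative chaos. The mechanism is the same in both cases. The wall is touched only by rare deep minima of the field, whose frequency depends exponentially on the local height, so the reflection averages to an exponential drift. For $d\geq3$ the fluctuations are small on the scale of this exponential, and (\ref{lim3}) is the linearization of $\partial_tw=\Delta w+e^{-w}$ at $w=\log t$.

Equations of type (\ref{lim2}) were studied by Garban \cite{Ga}, and for all subcritical couplings by Hoshino, Kawabi and Kusuoka \cite{HKK}. The coupling selected by the wall is the endpoint excluded there, so we include the uniqueness argument that we need.

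The main external input for $d=2$ is a theorem of Biskup, Gufler and Louidor \cite{BGL} on the extremes of the free field, which builds on \cite{BrDZ} and \cite{BL}. For $d\geq3$ it is Pickands' theorem \cite{P}. We also borrow the forward-backward martingales of \cite{LZ}, the variance bound of \cite{KV}, coupling by change of measure \cite{ATW}, \cite{Z1}, the $L^1$ method of \cite{BS}, and the barrier method for critical chaos \cite{DRSV}, \cite{RV}. The emergence of a zero order term from small obstacles is familiar in homogenization; see \cite{CM}.

\vskip 0.3cm
Section 2 states the results, and Section 3 contains comparison estimates for the reflecting systems. The next three sections concern $d=2$. Section 4 deals with the limit equation. In Section 5 we identify the reflection term in equilibrium. In Section 6 we leave equilibrium and prove, by induction over scales, that the solution reaches its final height up to $O(1)$ in arbitrarily short time. Section 7 treats $d\geq3$ and is independent of Sections 4--6. There convexity turns a law of large numbers into a central limit theorem.

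\begin{remark}
We consider additive noise and periodic boundary conditions only, and we obtain no rate of convergence.
\end{remark}

\section{The discretization scheme and the main results}

Let $\T=(\R/\Z)^d$, with scalar product $\la\cdot,\cdot\ra$, norms $\|\cdot\|_p$ and Sobolev spaces $H^s$. Let $H_n$ be the space of functions that are constant on the cubes $x+[0,1/n)^d$, where $x$ runs over the \emph{sites} $n^{-1}\Z^d/\Z^d$. Let $\Pi_n$ be the orthogonal projection onto $H_n$. Put
$$\Delta_nv(x)=n^2\sum_{e\in\Z^d,\,|e|=1}\big(v(x+e/n)-v(x)\big),\qquad P^n_t=e^{t\Delta_n},\qquad P_t=e^{t\Delta}.$$
Let $W$ be a cylindrical Wiener process on $L^2(\T)$ and $W^n=\Pi_nW$. The $d$-dimensional version of the scheme of \cite{Z2} is the system in $H_n$
\begin{equation}\label{scheme}
du^n=(\Delta_nu^n+f)\,dt+\sigma\,dW^n+d\eta^n,\qquad u^n\geq0 .
\end{equation}
At each site, $\eta^n$ is continuous, nondecreasing, starts from $0$, and increases only when $u^n=0$. Unless stated otherwise, $f=0$ and $u^n(0)$ is deterministic. Multiplying $u^n$ by a constant changes only $\sigma$ in the equation, so we fix
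$$\sigma^2=4\pi\ \text{ if } d=2,\qquad \sigma^2=2\ \text{ if }d\geq3 .$$

In \emph{lattice units}, $\su(s,x)=n^{1-d/2}u^n(s/n^2,x/n)$ solves
\begin{equation}\label{micro}
d\su=\Delta_{\Z^d}\su\,ds+\sigma\,dB+d\eta,\qquad\su\geq0,
\end{equation}
on $(\Z/n\Z)^d$, with independent standard Brownian motions $B_x$. Let $p^n_s(x,y)$ be the heat kernel of $\Delta_{\Z^d}$ on this torus, and let $h_n(s)=E\su(s,0)$ for the solution started from $0$. The index $n=\infty$ refers to the system on $\Z^d$, which is the limit of the periodic ones. For $d\geq3$ put $g=\int_0^\infty p^\infty_s(0,0)\,ds$.

\vskip 0.3cm
For $d=2$ put
$$m_r=2\log r-\tfrac34\log\log r\qquad(r\geq3).$$
Let $\phi$ be the Gaussian free field on $\T$ with zero average and covariance $2\pi(-\Delta)^{-1}$, and let $\mu$ be its law. Call a random element $U$ of $H^{-2}$ \emph{regular} if the law of $U-\la U,1\ra$ is absolutely continuous with respect to $\mu$. Let $\rho_k$ be the uniform probability measure on the circle of radius $e^{-k}$ about $0$. For regular $U$ the measures
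$$M_k(U)=\sqrt k\,e^{-2k}\,e^{-2\rho_k*U(x)}\,dx$$
converge weakly, in probability, to the critical chaos $M(U)$; see Section 4. We write $|\alpha|$ for the total variation norm of a measure $\alpha$.

\begin{definition}
A continuous $H^{-2}$-valued process $(U(t))_{t>0}$ is a solution of (\ref{lim2}) if

(i) $U(t)$ is regular for every $t>0$;

(ii) almost surely, for all $0<s<t$ and smooth $\vp$, we have $\int_s^t|M(U(r))|\,dr<\infty$ and
$$\la U(t)-U(s),\vp\ra=\int_s^t\big(\la U(r),\Delta\vp\ra+\lambda\la M(U(r)),\vp\ra\big)dr+\sigma\la W(t)-W(s),\vp\ra .$$
It has initial value $U_0$ if (ii) also holds for $s=0$, with $U(0)=U_0$.
\end{definition}

We take $\lambda=4\pi c_*$, where $c_*>0$ is the absolute constant in Theorem \ref{bgl}.

\begin{theorem}\label{main2}
Let $d=2$ and $0<\ve<T$.

(a) For every $U_0\in C(\T)$, equation (\ref{lim2}) has a unique solution $U$ with initial value $U_0$. If $u^n(0)-m_n\to U_0$ uniformly, then $u^n-m_n\to U$ in probability in $C([0,T];H^{-2})$.

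(b) As $K\to\infty$, the solutions $U^K$ with initial value $-K$ decrease, at each $t>0$, to a solution $U^\infty$. Suppose that $\max u^n(0)-m_n\to-\infty$, as is the case when $u^n(0)=\Pi_nu_0$ for a bounded $u_0\geq0$. Then
$$u^n-m_n\longrightarrow U^\infty\quad\text{in probability in }C([\ve,T];H^{-2}).$$
\end{theorem}

\begin{theorem}\label{main3}
Let $d\geq3$ and $u^n(0)=\Pi_nu_0$ for a bounded $u_0\geq0$. Put $a_n(t)=n^{d/2-1}h_n(n^2t)$. For every $t>0$ we have $a_n(t)\sim2n^{d/2-1}\sqrt{g\log n}$ and
$$\lim_{n\to\infty}E\Big\|u^n(t)-a_n(t)-\sqrt2\int_0^t\frac rt\,P_{t-r}\,dW(r)\Big\|_{H^{-d}}^2=0 .$$
\end{theorem}

\begin{theorem}\label{height}
There is a constant $c_0\in\R$ such that, as $s\to\infty$,
\begin{align*}
h_\infty(s)&=\log s-\tfrac34\log\log s+c_0+o(1)&&(d=2),\\
h_\infty(s)^2&=2g\big(\log s+\tfrac12\log\log s-\log(g\sqrt\pi)\big)+o(1)&&(d\geq3).
\end{align*}
\end{theorem}

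\section{Comparison estimates for the reflecting systems}

The Skorohod map is Lipschitz, so (\ref{scheme}) has a unique solution for every continuous path $W^n$ and every bounded measurable $H_n$-valued drift $f$. We write $u^n[\psi]$ for the solution started from $\psi$. With $X^n(t)=\sigma\int_0^tP^n_{t-r}dW^n(r)$,
\begin{equation}\label{mild}
u^n(t)=P^n_tu^n(0)+X^n(t)+\int_0^tP^n_{t-r}\big(f\,dr+d\eta^n(r)\big).
\end{equation}

\begin{lemma}\label{comp}
Let $(u,\eta)$ and $(u',\eta')$ solve (\ref{scheme}) with the same noise and with drifts $f,f'$. Put $w=u-u'$. At each site,
\begin{equation}\label{kato}
dw^+\leq\big(\Delta_nw^++(f-f')\one_{w>0}\big)dt-\one_{w>0}\,d\eta' .
\end{equation}
Consequently
\begin{equation}\label{contr}
w^+(t)\leq P^n_tw^+(0)+\int_0^tP^n_{t-r}(f-f')^+dr,
\end{equation}
and likewise with absolute values. Moreover, $u(t,x)$ is a nondecreasing convex function of $(u(0),f)$.
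\end{lemma}

\begin{proof}
The function $w$ is continuous and of finite variation, so $dw^+=\one_{w>0}\,dw$. On $\{w>0\}$ we have $u>0$ and hence $d\eta=0$. Also $\one_{w>0}\Delta_nw\leq\Delta_nw^+$. This gives (\ref{kato}) and (\ref{contr}). We did not use that $d\eta'$ is carried by $\{u'=0\}$. We may therefore take for $u'$ a convex combination of solutions, which proves convexity.
\end{proof}

\begin{lemma}\label{conc}
Let $\Sigma^2=\sigma^2\int_0^t\|P^n_r|\vp|\,\|_2^2\,dr$. Then $Z=\la u^n(t),\vp\ra$ satisfies $\mathrm{Var}\,Z\leq\Sigma^2$ and $P(|Z-EZ|>y)\leq2e^{-y^2/2\Sigma^2}$.
\end{lemma}

\begin{proof}
By (\ref{contr}), $Z$ is $\Sigma$-Lipschitz along the Cameron--Martin space. Apply the Gaussian Poincar\'e and concentration inequalities \cite{B}.
\end{proof}

For $a\geq0$ let $\Psi_n(s,a)$ be the mean at time $s$ of the solution of (\ref{micro}) started from the constant $a$. By translation invariance,
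$$e_n(s,a):=\Psi_n(s,a)-a$$
is the mean reflection at one site up to time $s$. Thus $\Psi_n$ is nondecreasing in $s$. By Lemma \ref{comp}, $\Psi_n$ is nondecreasing and convex in $a$, while $e_n$ is nonincreasing in $a$. The Markov property and Jensen's inequality give
\begin{equation}\label{jensen}
h_n(s+s')\geq\Psi_n\big(s',h_n(s)\big).
\end{equation}
Since $\Psi_n\to\Psi_\infty$, estimates on $\Psi_n$ that are uniform in $n$ hold for $n=\infty$ too.

\section{The limit equation in dimension two}

In Sections 4--6 we have $d=2$. Let $\phi_n$ be the centred Gaussian element of $H_n$ with zero average and covariance $2\pi(-\Delta_n)^{-1}$. Let $D=(0,1)^2\subset\T$. Let $\phi^D_n$ be the discrete free field, with the same normalization, that vanishes at the sites within distance $1/n$ of $\partial D$. Let $\phi^D$ be its continuum limit, and put
$$\xi_n=\sum_x\delta_{(x,\,\phi_n^D(x)+m_n)} .$$
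We quote the following from \cite[Section 2 and Theorem 2.3]{BGL}, after a change of sign and normalization. The first assertion comes from \cite{DRSV} and \cite{JS}.

\begin{theorem}\label{bgl}
The measures $M_k(\phi^D)$ converge vaguely on $D$, in probability, to an almost surely nonzero measure $M(\phi^D)$. The pair $(\phi^D_n,\xi_n)$ converges in law to $(\phi^D,\xi)$. Here the field is tested against functions with compact support, and the point measures carry the vague topology of $D\times[-\infty,\infty)$. Given $\phi^D$, the process $\xi$ is obtained from a Poisson process of intensity
$$2c_*\,M(\phi^D)(dx)\,e^{2z}dz$$
by adding to each atom $(x,z)$ a cluster of atoms $(x,z')$ with $z'\geq z$.
\end{theorem}

By the Markov property, $\phi=\phi^D+\hh$ with $\hh$ harmonic in $D$. So $M_k(\phi)\to e^{-2\hh}M(\phi^D)$ on $D$. Translates of $D$ cover $\T$, hence $M(\phi)$ exists and $0<|M(\phi)|<\infty$. By translation invariance, it almost surely gives no mass to a fixed Lebesgue null set. For constants $c$ we have $M(\phi+c)=e^{-2c}M(\phi)$. This defines $M(U)$ for regular $U$.

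We need the convergence in the stronger norm
$$\|\alpha\|_*=\sup\{\la\alpha,\vp\ra:\ \vp\in C^\infty(\T),\ \|\vp\|_\infty\leq1,\ \|\nabla\vp\|_2\leq1\}.$$

\begin{lemma}\label{chaos}
If $U$ is regular, then $\|\rho_k*M(U)-M_k(U)\|_*\to0$ in probability.
\end{lemma}

\begin{proof}
We may take $U=\phi$. It suffices to show that
\begin{equation}\label{equi}
\lim_{\delta\to0}\limsup_{k\to\infty}E\big[1\wedge\|(1-P_\delta)M_k\|_*\big]=0 .
\end{equation}
Indeed, lower semicontinuity then gives $\|(1-P_\delta)M\|_*\to0$ in probability. Convolution with $\rho_k$ contracts $\|\cdot\|_*$, and $\|P_\delta(\rho_k*M-M_k)\|_1\to0$ in probability for fixed $\delta$.

By translation invariance we may replace $M_k$ in (\ref{equi}) by its restriction to the square $A$ of side $1/10$ centred at $0$. Let $\zeta$ be the field on the unit disc with covariance $-\log|x-y|$. By the Markov property we can couple it with $\phi$ so that $\zeta+\phi$ is harmonic on $\{|x|<1/2\}$. Put $\zeta_j=\rho_j*\zeta$ for $j\geq1$, and $\zeta_0=0$. On $A$, the measure $M_k$ is bounded by a random constant, the same for all $k$, times
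$$\alpha_k=\sqrt k\,e^{2\zeta_k(x)-2k}\one_A(x)\,dx .$$
For fixed $x\in A$, the sequence $\zeta_j(x)$ is a standard Gaussian random walk. Put $S_j(x)=2j-\zeta_j(x)$. After tilting by $e^{2\zeta_k(x)-2k}$, the sequence $(S_j(x))_{j\leq k}$ is a standard Gaussian walk. For such a walk started at $a\geq0$, and for $b\geq0$, we use the ballot estimates (see \cite[Section 2]{AS})
\begin{equation}\label{ballot}
P_a\big(\min_{i\leq j}S_i\geq0\big)\leq\frac{C(1+a)}{(j+1)^{1/2}},\quad
P_a\big(\min_{i\leq j}S_i\geq0,\,S_j\leq b\big)\leq\frac{C(1+a)(1+b)^2}{(j+1)^{3/2}} .
\end{equation}

{\bf Step 1.} We show that $\inf_{j,\,x\in A}S_j(x)>-\infty$ almost surely. Suppose $j\geq2$ is the first index with $\min_AS_j\leq-b$. Take an $e^{-j}$-net of $A$ with at most $Ce^{2j}$ points. Some point $y$ of the net satisfies
$$S_i(y)>-b\ \ (i<j),\qquad S_{j-1}(y)\leq-b+V,$$
where $V=\sup_{|x-y|\leq e^{-j}}(\zeta_j(x)-\zeta_{j-1}(y))^+$. The circles defining these $\zeta_j(x)$ lie inside the one defining $\zeta_{j-1}(y)$. Hence $V$ is independent of $(\zeta_i(y))_{i<j}$. Its law does not depend on $j$ or $y$, and has Gaussian tails.

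The density of the original law with respect to the law tilted at step $j-1$ is $e^{2S_{j-1}(y)-2(j-1)}$. Summing over $y$ and $j$, we bound the total probability by $Ce^{-2b}E[e^{2V}N(V)]$. Here $N(v)$ is the mean number of visits of the walk to $(-b,-b+v]$ before it enters $(-\infty,-b]$. The Markov property at the first visit and (\ref{ballot}) give $N(v)\leq C(1+v)^3$. Since $S_1$ is continuous, the claim follows by letting $b\to\infty$.

{\bf Step 2.} Call $x$ \emph{good} if $S_j(x)\geq j^{1/10}$ for all $J\leq j\leq k$. Consider the points that are not good and satisfy $\min_{j\leq k}S_j(x)\geq-b$. By tilting and (\ref{ballot}), their expected $\alpha_k$-mass is at most
$$C_b\sqrt k\sum_{j=J}^kj^{3/10-3/2}(k-j+1)^{-1/2}\leq C_bJ^{-1/5}.$$
By Step 1, the mass of all points that are not good tends to $0$ in probability as $J\to\infty$, uniformly in $k$.

{\bf Step 3.} For a positive measure $\alpha$ put
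$$I_L(\alpha)=\iint_{|x-y|\leq e^{-L}}\log\frac1{|x-y|}\,\alpha(dx)\alpha(dy).$$
Let $J\leq L\leq k$, $|x-y|\leq e^{-L}$ and $l=k\wedge\lceil\log(2/|x-y|)\rceil$. The increments of $\zeta_j(x)$ and of $\zeta_j(y)$ between steps $l$ and $k$ are independent of each other and of $(\zeta_l(x),\zeta_l(y))$. Let $\alpha_k'$ be the restriction of $\alpha_k$ to the good points. By (\ref{ballot}), its two-point density is at most
$$\frac{Ck}{k-l+1}\,E\prod_{z\in\{x,y\}}e^{2\zeta_l(z)-2l}(1+S_l(z))\one_{S_l(z)\geq l^{1/10}} .$$
The factor with $z=y$ is at most $e^{2l-l^{1/10}}$. The other factor has mean at most $C\sqrt l$, and $k/(k-l+1)\leq l$. Hence
$$EI_L(\alpha'_k)\leq C\sum_{l\geq L}l^{5/2}e^{-l^{1/10}} .$$

Finally, a positive measure satisfies $\|(1-P_\delta)\alpha\|_*\leq2|\alpha|$. By Fourier series and the heat kernel bound, it also satisfies
$$\|(1-P_\delta)\alpha\|_*^2\leq\int_0^\delta\la P_s\alpha,\alpha\ra\,ds\leq CI_L(\alpha)+C\delta e^{2L}|\alpha|^2\qquad(\delta\leq1).$$
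Use the second bound for the good part of $M_k$ and the first for the rest. The masses $|M_k|$ are tight. Letting $k\to\infty$, $\delta\to0$, $L\to\infty$ and $J\to\infty$, in this order, gives (\ref{equi}).
\end{proof}

\begin{proposition}\label{unique}
Two solutions of (\ref{lim2}) with the same noise and the same initial value coincide.
\end{proposition}

\begin{proof}
Let $w=U-U'$ and $\alpha=\lambda(M(U)-M(U'))$. Then $w(t)=\int_0^tP_{t-s}\alpha(s)\,ds\in L^1(\T)$. Write
$$\rho_k*\alpha=f_k+r_k,\qquad f_k=\lambda\big(M_k(U)-M_k(U')\big).$$
The continuous function $f_k$ satisfies $f_k\cdot(\rho_k*w)\leq0$. Put $v=P_\delta\rho_k*w$. Since $\|\nabla\tanh v\|_2^2\leq\int\tanh'(v)|\nabla v|^2$, we have
$$\frac d{dt}\int\log\cosh v\leq\min\Big(|\alpha|,\ \la P_\delta f_k,\tanh v\ra+\|r_k\|_*+\|r_k\|_*^2\Big).$$
As $\delta\to0$, the bracket tends to $\la f_k,\tanh(\rho_k*w)\ra\leq0$. Fatou's lemma gives
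$$\int\log\cosh\big(\rho_k*w(t)\big)\leq\int_0^t\min\big(|\alpha|,\ \|r_k\|_*+\|r_k\|_*^2\big)\,ds .$$
By Lemma \ref{chaos}, $\|r_k\|_*\to0$ for $ds\otimes P$-almost every $(s,\omega)$ along a subsequence. Dominated convergence yields $w(t)=0$.
\end{proof}

\section{The stationary scheme in dimension two}

For $\theta>0$, the system (\ref{scheme}) with $f=-2\pi\theta$ is reversible for the probability measure
$$\nu_n^\theta(du)\propto\exp\Big(-\frac1{4\pi}\la u,-\Delta_nu\ra-\theta\la u,1\ra\Big)\one_{u\geq0}\,du .$$
Let $\bar a_n^\theta$ be its mean, which is constant in space. Let $\nu^\theta$ be the law of $U=\phi+c$ under the probability measure proportional to
$$\exp\big(-\theta c-c_*|M(\phi+c)|\big)\,\mu(d\phi)\,dc .$$
The next proof shows that this can be normalized. We omit $\theta$ when $\theta=1$.

\begin{proposition}\label{static}
(i) Let $G$ be bounded and continuous on $H^{-2}$. Let $0\leq\gamma_n\in H_n$ converge uniformly to $\gamma\in C(\T)$. Then
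$$\int G(u-m_n)\one_{u\geq\gamma_n}\,d\nu_n^\theta\to\int G(U)\exp\big(-c_*\la M(U),e^{2\gamma}-1\ra\big)\,d\nu^\theta .$$

(ii) The limit of $\bar a_n^\theta-m_n$ as $n\to\infty$ exists, and it tends to $-\infty$ as $\theta\to\infty$.

(iii) We have $\int|M|\,d\nu<\infty$. Uniformly in $n$, $y\geq0$ and $\vp\in L^2(\T)$,
$$\nu_n(\la u,1\ra\leq m_n-y)\leq Ce^{-y^2/C},\qquad\int\la u-m_n,\vp\ra^2d\nu_n\leq C\|\vp\|_2^2 .$$
\end{proposition}

\begin{proof}
We first show, with no sign condition on $\gamma_n$, that
\begin{equation}\label{void}
E[G(\phi_n);\ \phi_n+m_n\geq\gamma_n]\to E\big[G(\phi)\exp(-c_*\la M(\phi),e^{2\gamma}\ra)\big].
\end{equation}
The Markov property gives $\phi_n=\phi_n^D+\hh_n$, where $\hh_n$ is discrete harmonic inside $D$ and $\hh_n+\la\phi^D_n,1\ra$ is independent of $\phi_n^D$. The Green functions converge, so these Gaussian fields converge in law in $H^{-2}$, and the harmonic ones also converge locally uniformly in $D$. Hence $(\phi_n,\hh_n,\xi_n)$ converges in law to $(\phi,\hh,\xi)$, and given $(\phi^D,\hh)$ the law of $\xi$ is as in Theorem \ref{bgl}.

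Let $A\subset D$ be a closed square. The inequality $\phi_n+m_n\geq\gamma_n$ holds on $A$ exactly when $\xi_n$ has no atom with $x\in A$ and $z<\gamma_n(x)-\hh_n(x)$. In the limit this event depends only on the Poisson atoms, which avoid the boundary of the region. Its conditional probability is
$$\exp\Big(-c_*\int_Ae^{2\gamma-2\hh}\,dM(\phi^D)\Big)=\exp\Big(-c_*\int_Ae^{2\gamma}\,dM(\phi)\Big).$$
It remains to remove $A$. Let $\Gamma_n$ be the set of sites where $\phi_n+m_n\leq\max\gamma+1$. The number of its points in a closed square of $D$ is tight by Theorem \ref{bgl}. Finitely many translates of such a square cover $\T$, so $\#\Gamma_n$ is tight. By translation invariance,
$$P(\Gamma_n\not\subset A)\leq P(\#\Gamma_n>j)+j\big(\mathrm{Leb}(\T\setminus A)+o(1)\big).$$
Letting $A\uparrow D$ and then $j\to\infty$ proves (\ref{void}).

In particular $Y_n=-\min\phi_n-m_n$ is tight, and $P(Y_n\leq c)$ has a positive limit for every $c$. Let $\Phi$ be the standard normal distribution function. By Ehrhard's inequality \cite{B}, $c\mapsto\Phi^{-1}(P(Y_n\leq c))$ is concave. Together with tightness, this gives
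$$P(Y_n\leq-y)\leq Ce^{-y^2/C}\qquad(y\geq0).$$
Now $\nu_n^\theta$ is the law of $m_n+\phi_n+c$ under the weight $e^{-\theta c}\one_{c\geq Y_n}\,dc$. So (i) follows from (\ref{void}) by dominated convergence.

The density of $c$ is proportional to $e^{-\theta c}P(Y_n\leq c)$. This gives the tail bound in (iii) and bounds the moments of $c$. It also gives (ii), because the limiting density is positive everywhere. The density of the zero-average part with respect to the law of $\phi_n$ is proportional to $e^{-\theta Y_n}$, and is bounded in $L^2$. The Cauchy--Schwarz inequality gives the second moment bound. Finally, integration by parts in $c$ gives $2c_*\int|M|\,d\nu=1$.
\end{proof}

Let $(\bar u^n,\bar\eta^n)$ be the stationary solution with $f=-2\pi$, driven by $W^n$. Put $\bar U^n=\bar u^n-m_n$.

\begin{proposition}\label{bg}
The pairs $(\bar U^n,\bar\eta^n)$ are tight in $C([0,T];H^{-2})^2$. For every limit point $(\bar U,\bar\eta)$, the law of $\bar U(t)$ is $\nu$, and
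$$\bar\eta(t)=\lambda\int_0^tM(\bar U(s))\,ds .$$
\end{proposition}

\begin{proof}
{\bf Step 1.} Fix a smooth $\vp>0$ and put $\vp_n=\Pi_n\vp$. The process $Z=\la\bar u^n,\vp\ra$ satisfies
$$dZ=b(\bar u^n)\,ds+d\la\bar\eta^n,\vp\ra+\sigma\,d\la W^n,\vp\ra,\qquad b(u)=\la u,\Delta_n\vp\ra-2\pi\la1,\vp\ra .$$
The reversed process $\hat u(s)=\bar u^n(t-s)$ has the same law as $\bar u^n$. The reflection at a site is a local time, that is, a limit of rescaled occupation times. So the reflection measure of $\hat u$ is the time reversal of $d\bar\eta^n$. For smooth bounded $F$ on $H_n$, Riemann sums give
$$\int_0^tF(\bar u^n)\,dZ+\int_0^tF(\hat u)\,d\hat Z=-[F(\bar u^n),Z]_t=-4\pi\int_0^t\partial_{\vp_n}F(\bar u^n)\,ds .$$
Therefore
\begin{equation}\label{fb}
N_t:=\int_0^tF(\bar u^n)\,d\la\bar\eta^n,\vp\ra+\int_0^t(Fb+2\pi\partial_{\vp_n}F)(\bar u^n)\,ds
\end{equation}
is the average of a forward and a backward stochastic integral, and $EN_t^2\leq Ct\int F^2d\nu_n$.

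Let $\ell(u)=\min_xu(x)/\vp_n(x)$. Then $\ell(u+r\vp_n)=\ell(u)+r$, and mollifications of $\ell$ have the same property. By approximation we may take $F=(1-\ell/\delta)^+$ in (\ref{fb}), with $\partial_{\vp_n}F=-\delta^{-1}\one_{\ell<\delta}$. This $F$ equals $1$ on the support of $d\bar\eta^n$. A shift of $u$ shows that $\nu_n(u\geq r)=e^{-r}$ for constants $r\geq0$, so $\int F^2d\nu_n\leq C\delta$. Also $\int b^2d\nu_n\leq C$ by Proposition \ref{static}(iii). For $t\leq T$ we obtain
\begin{equation}\label{layer}
E\Big|\la\bar\eta^n(t),\vp\ra-\frac{2\pi}\delta\int_0^t\one_{\ell(\bar u^n(s))<\delta}\,ds\Big|\leq C\sqrt\delta .
\end{equation}

{\bf Step 2.} For $\vp=1$ and $t,\delta\leq1$, formula (\ref{fb}) gives $E\la\bar\eta^n(t),1\ra^2\leq C(t\delta+t^2/\delta^2)$. With $\delta=t^{1/3}$ the bound is $Ct^{4/3}$. By stationarity and Kolmogorov's criterion, $\la\bar\eta^n,1\ra$ is tight in $C([0,T])$.

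Finite measures embed in $H^{-3/2}$, and $P^n_t$ is a contraction there. The covariances of $W^n$ have bounded trace in this space, so It\^o's formula gives $E\sup_{t\leq T}\|X^n(t)\|^2_{H^{-3/2}}\leq C$. By (\ref{mild}) and Proposition \ref{static}(iii), the paths of $(\bar U^n,\bar\eta^n)$ are bounded in probability in $H^{-3/2}$. By (\ref{scheme}) they are equicontinuous in probability in $H^{-7/2}$. Interpolation gives tightness.

{\bf Step 3.} Let $y(U)$ be the vector of real Fourier coefficients of $U$ with frequencies $|k|\leq N$, and let $n>2N$. Put
$$q_n(y)=\nu_n\big(\ell<\delta\mid y(u-m_n)=y\big),\qquad\chi(u)=\one_{\ell(u)<\delta}-q_n(y(u-m_n)).$$
Given $y$, the measure $\nu_n$ is a Gaussian measure with covariance at most $CN^{-2}$, conditioned on a convex set. The Brascamp--Lieb inequality \cite{BrL} on each fibre gives, for all smooth $F$,
$$\Big|\int\chi F\,d\nu_n\Big|^2\leq CN^{-2}\int\|\nabla F\|_2^2\,d\nu_n .$$
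The last integral is a constant multiple of the Dirichlet form of $\bar u^n$. By the spectral theorem, as in \cite{KV},
\begin{equation}\label{kv}
E\Big(\int_0^t\chi(\bar u^n(s))\,ds\Big)^2\leq CtN^{-2}.
\end{equation}

The set $\{\ell\geq\delta\}=\{u\geq\delta\vp_n\}$ is convex. By Pr\'ekopa's theorem, $y$ has a log-concave density both under $\nu_n$ and under $\one_{\ell\geq\delta}\,\nu_n$. By Proposition \ref{static}(i), both laws converge weakly to absolutely continuous limits. For log-concave densities this implies convergence in $L^1$ \cite[Proposition 2]{CS}. Hence, if $G$ is a bounded continuous function of $y$,
$$\limsup_n\int\Big|\frac{2\pi}\delta q_n-G\Big|\,d\nu_n\leq\int|G_\delta-G|\,d\nu,$$
where
$$G_\delta=\frac{2\pi}\delta\Big(1-\exp\big(-c_*\la M,e^{2\delta\vp}-1\ra\big)\Big).$$
Since $|M|\in L^1(\nu)$, we have $G_\delta\to\lambda\la M,\vp\ra$ in $L^1(\nu)$ as $\delta\to0$. Combine this with (\ref{layer}) and (\ref{kv}). Keeping $G$ fixed, let $n\to\infty$, $N\to\infty$ and $\delta\to0$. We get
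$$E\Big|\la\bar\eta(t),\vp\ra-\int_0^tG(\bar U(s))\,ds\Big|\leq t\int\big|\lambda\la M,\vp\ra-G\big|\,d\nu .$$
Such functions $G$ are dense in $L^1(\nu)$, and $\bar U(s)$ has law $\nu$ by Proposition \ref{static}(i). The result follows.
\end{proof}

\section{The convergence of the scheme in dimension two}

\begin{lemma}\label{entropy}
Let $0<s<t\leq T$ and $R>0$. For every measurable set $A$ of paths $(u(r),\eta(r)-\eta(t))_{t\leq r\leq T}$,
$$P(u^n\in A)\leq P\big(\|u^n(s)-\bar u^n(s)\|_2>R\big)+\frac{1+\pi T+R^2/(t-s)}{\log\big(1/P(\bar u^n\in A)\big)} .$$
\end{lemma}

\begin{proof}
Condition on the past at time $s$, and suppose that the distance at time $s$ is at most $R$. Start a solution $u'$ from $\bar u^n(s)$. Give it the drift $\frac R{t-s}\frac{u^n-u'}{\|u^n-u'\|_2}$ until it meets $u^n$, and drift $0$ afterwards. Neither $\Delta_n$ nor the reflection increases the $L^2$ distance, so the two solutions meet by time $t$.

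Girsanov's theorem changes the drift of $u'$ into $-2\pi$ at an entropy cost of at most $H=\pi T+R^2/(t-s)$. Let $P'$ and $Q'$ be the conditional laws of the paths of $u^n$ and $\bar u^n$ on $[t,T]$. The entropy inequality gives $\beta P'(A)\leq H+e^\beta Q'(A)$ for all $\beta>0$. Take expectations and choose $e^{-\beta}=P(\bar u^n\in A)$.
\end{proof}

\begin{lemma}\label{limit}
Suppose that
\begin{equation}\label{near}
\limsup_nE\|u^n(s)-\bar u^n(s)\|_1<\infty\quad\text{for every }s>0 .
\end{equation}
Then the same holds for the $L^2$ norm, and $u^n-m_n$ is tight in $C((0,\infty);H^{-2})$. Every limit point $(U,W)$ of $(u^n-m_n,W)$ solves (\ref{lim2}), and $E\la u^n(t)-m_n,1\ra\to E\la U(t),1\ra$ along the corresponding subsequence.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{contr}), since $P^n_s:L^1\to L^2$ is bounded on $H_n$ uniformly in $n$. Let $Q_n$ and $\bar Q_n$ be the laws on $[t,T]$ of the two recentred paths, together with their reflection increments. By Lemma \ref{entropy}, for every $\ve>0$ there is $C_\ve$ such that
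$$Q_n(A)\leq\ve+C_\ve/\log(1/\bar Q_n(A))\quad\text{for all $A$ and all large $n$}.$$
So $(Q_n)$ inherits tightness from $(\bar Q_n)$. Applying the bound to small neighbourhoods of compact sets shows that limit points along a common subsequence satisfy $Q\ll\bar Q$. By Proposition \ref{bg}, $U(t)$ is regular and the limiting reflection is $\lambda M(U)\,dt$. The other terms of (\ref{scheme}) are linear and pass to the limit. The means converge because $\mathrm{Var}\la u^n(t),1\ra\leq4\pi t$ by Lemma \ref{conc}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}(a).}
By Proposition \ref{static}(ii) there is $\theta$ with $\bar a_n^\theta\leq u^n(0)$ for large $n$. Let $(u',\eta')$ be the solution with drift $-2\pi\theta$ started from the constant $\bar a^\theta_n$. Then $u'\leq u^n$, and integrating (\ref{contr}) over $\T$ gives $\la\eta^n(t),1\ra\leq\la\eta'(t),1\ra$. By Jensen's inequality, $Eu'(t)$ is at most the mean $\bar a_n^\theta$ of the stationary solution. Hence
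\begin{equation}\label{init}
E\la\eta^n(t),1\ra\leq E\la\eta'(t),1\ra\leq2\pi\theta t .
\end{equation}
Also $E\la\bar\eta^n(t),1\ra=2\pi t$, and $E\|P^n_s\bar U^n(0)\|_2^2\leq C_s$ by Proposition \ref{static}(iii). So (\ref{near}) follows from (\ref{mild}).

By (\ref{init}) and the proof of Lemma \ref{limit}, the process $\la\eta^n,1\ra$ is tight in $C([0,T])$. Step 2 of Proposition \ref{bg} then shows that $(u^n-m_n,\eta^n)$ is tight on $[0,T]$. Every limit point is a solution with initial value $U_0$. By Proposition \ref{unique}, joint limits along any two subsequences lie on the diagonal. The criterion of Gy\"ongy and Krylov \cite[Lemma 1.1]{GK} gives convergence in probability, and the limit is a solution. \hfill$\square$

\vskip 0.3cm
To start from the wall we need to compare tori of different sizes.

\begin{lemma}\label{local}
There are numbers $p(t)<1$, with $p(t)\to0$ as $t\to0$, such that for $8\leq L\leq n\leq\infty$ and $a\geq0$,
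$$e_n(tL^2,a)\geq(1-p(t))\,e_L(tL^2,a)-C\sqrt t .$$
The same holds with $e_n$ and $e_L$ interchanged.
\end{lemma}

\begin{proof}
Work in lattice units. Drive both systems by the same Brownian motions in $Q=\{|x|_\infty<L/3\}$. Let $X^L$ and $X^n$ be their stochastic convolutions. Let $X^Q$ be the stochastic convolution in $Q$ with Dirichlet kernel $p^Q$.

Let $|x|_\infty\leq L/4$. For $z\notin Q$ we have $p^n_r(z,x)\leq CL^{-2}$ for all $r$. By the strong Markov property and symmetry, $0\leq p_r^n(x,y)-p_r^Q(x,y)\leq CL^{-2}$ for all $y$. The sum of these differences over $y$ is at most $1$. So $X^n(r,x)-X^Q(r,x)$ has variance at most $Ct$ for $r\leq tL^2$, and the same holds for $X^L$. By (\ref{mild}),
$$E(\su^L-\su^n)^+(r,x)\leq C\sqrt t+e_L(tL^2,a).$$
By (\ref{kato}), $(\su^L-\su^n)^+$ is a subsolution of the heat equation in $Q$, with zero initial value. Let $p(t)$ be the supremum over $L\geq8$ of the probability that the random walk from $0$ leaves $\{|x|_\infty<L/8\}$ by time $tL^2$. Stopping the walk there gives
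$$e_L(tL^2,a)-e_n(tL^2,a)\leq p(t)\big(C\sqrt t+e_L(tL^2,a)\big).$$
The invariance principle gives $p(t)<1$, and Doob's inequality gives $p(t)\leq Ct$. The argument is symmetric in the two systems.
\end{proof}

\begin{proposition}\label{rise}
There is $C$ such that $h_n(s)\geq m_{\sqrt s}-C$ whenever $9\leq s\leq n^2$ and $n\leq\infty$.
\end{proposition}

\begin{proof}
We first find $t_0>1$ such that
\begin{equation}\label{push}
\lim_{K\to\infty}\liminf_{n\to\infty}e_n(t_0n^2,m_n-K)=\infty .
\end{equation}
Let $u^n=u^n[m_n-K]$. It is within $K$ of $u^n[m_n]$, which satisfies (\ref{near}). Apply Lemma \ref{entropy} with $s=1$, $t=T=t_0$ and $R=2K$, and use Proposition \ref{static}(iii). For large $K$ and $n$,
$$P\big(\la u^n(t_0),1\ra\leq m_n-K/2\big)\leq\frac CK+\frac C{K^2}\Big(1+\pi t_0+\frac{4K^2}{t_0-1}\Big),$$
with $C$ independent of $t_0$ and $K$. Fix $t_0$ so large that the right side is at most $1/2$ for large $K$. Since
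$$0\leq\la\eta^n(t_0),1\ra=\la u^n(t_0),1\ra-(m_n-K)-\sigma\la W(t_0),1\ra,$$
we get $e_n(t_0n^2,m_n-K)\geq K/4-\sigma\sqrt{t_0}$. This proves (\ref{push}).

By Lemma \ref{local} there are $K_0,L_0$ with $e_n(t_0L^2,m_L-K_0)\geq2$ for all $n\geq L\geq L_0$. The monotonicity of $\Psi_n$ and $e_n$ in $a$ gives
$$\Psi_n(t_0L^2,a)\geq\min(a,m_L-K_0)+2\qquad(a\geq0).$$
Put $L_j=2^jL_0$, $s_j=t_0\sum_{i<j}L_i^2$ and $K_1=\max(K_0,m_{L_0})$. Note that $m_{2L}-m_L\leq2\log2<2$. By (\ref{jensen}) and induction, $h_n(s_j)\geq m_{L_j}-K_1$ as long as $L_j\leq n$. Since $s_j\leq t_0L_j^2$ and $h_n$ is nonnegative and nondecreasing, the proposition follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}(b).}
For every $K$ and all large $n$ we have $u^n[0]\leq u^n\leq u^n[m_n-K]$. Since $m_{n\sqrt s}-m_n\to\log s$, Proposition \ref{rise} and (\ref{init}) give
$$E\|u^n[m_n](s)-u^n(s)\|_1\leq\Psi_n(sn^2,m_n)-h_n(sn^2)\leq C_s .$$
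So (\ref{near}) holds. Let $(U,W)$ be a limit point. It is a solution, and by part (a) we have $U(t)\leq U^{K+1}(t)\leq U^K(t)$ as distributions.

Given $\ve>0$, there is $K$ with $h_n(\ve n^2)\geq m_n-K$ for large $n$. By (\ref{jensen}), $h_n((t+\ve)n^2)\geq\Psi_n(tn^2,m_n-K)$. In the limit,
$$E\la U(t+\ve),1\ra\geq\inf_KE\la U^K(t),1\ra .$$
The left side is continuous in $\ve$, because $U$ is continuous and the variances are locally bounded. Let $\ve\to0$. It follows that the expected mass of the positive measure $U^K(t)-U(t)$ tends to $0$. Hence $U(t)=\lim_KU^K(t)$ almost surely. Every limit point is thus the same measurable function of $W$, which implies convergence in probability. \hfill$\square$

\vskip 0.3cm
\noindent{\bf Proof of Theorem \ref{height} for $d=2$.}
Fix $K$ and an integer $R\geq1$. Since $m_L-m_{RL}\to-2\log R$, Theorem \ref{main2}(a) and Lemma \ref{limit} show that $e_{RL}(L^2,m_L-K)$ has a finite limit as $L\to\infty$. Apply Lemma \ref{local} to the sizes $RL$ and $\infty$ with $t=R^{-2}$, and let $R\to\infty$. We find that
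$$\Lambda(K)=\lim_{L\to\infty}\big(\Psi_\infty(L^2,m_L-K)-m_L\big)$$
exists and is finite.

Let $\underline c$ and $\overline c$ be the lower and upper limits of $h_\infty(s)-m_{\sqrt s}$. Monotonicity gives $\overline c\leq\Lambda(K)$ for all $K$. Given $\ve>0$, Proposition \ref{rise} and (\ref{jensen}) provide $K$ such that $h_\infty((1+\ve)L^2)\geq\Psi_\infty(L^2,m_L-K)$ for large $L$. Hence $\underline c+\log(1+\ve)\geq\Lambda(K)\geq\overline c$. So $\underline c=\overline c\in\R$. \hfill$\square$

\section{The convergence of the scheme in higher dimensions}

Let $d\geq3$. Put
$$F(a)=\frac{e^{-a^2/2g}}{\sqrt{2\pi g}},\qquad\Theta(a)=\int_0^a\frac{dz}{F(z)}\sim\frac g{aF(a)}\quad(a\to\infty).$$
We begin in lattice units. Let $\tilde X$ be the stationary solution on $\Z^d$ of the linear equation. It is centred, with covariance $\int_{|s-s'|}^\infty p_r^\infty(x,y)\,dr$. At one site the correlation is $1-|s|/g+o(s)$ near $0$, and it is less than $1$ for $s\neq0$. For such a process, Pickands' theorem \cite{P} states that $P(\sup_{s\leq\tau}\tilde X(s,0)>z)\sim\tau zF(z)/g$ as $z\to\infty$, for fixed $\tau>0$. Integrating in $z$,
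\begin{equation}\label{pick}
E\Big(\sup_{0\leq s\leq\tau}\tilde X(s,0)-a\Big)^+\sim\tau F(a).
\end{equation}
Since $p^n_r(0,0)\leq C(r^{-d/2}+n^{-d})$, Lemma \ref{conc} applies to $\sum_yp^n_R(x,y)\su(s,y)$ with
\begin{equation}\label{sig}
\Sigma^2\leq C(R^{-1/2}+sn^{-3})\qquad(R\geq1).
\end{equation}

\begin{lemma}\label{rate}
Put $R=a^{10}$ and $S=a^{11}$. As $a\to\infty$, uniformly in $n\geq e^a$ and $s\leq n^{5/2}$:

(i) if $h_n(s)\geq a$, then $h_n(s+R+1)-h_n(s+R)\leq(1+o(1))F(a)$;

(ii) if $h_n(s)\leq a$, then $h_n(s+S)-h_n(s)\geq(1-o(1))SF(a)$.
\end{lemma}

\begin{proof}
Let $Y$ solve the linear equation started from $\su(s)$ at time $s$. Then
\begin{equation}\label{restart}
0\leq\su(s+t,x)=Y(t,x)+\sum_y\int_0^tp^n_{t-r}(x,y)\,\eta(s+dr,y).
\end{equation}
Let $Q$ be a cube of side about $a^{12}$ centred at $0$. The number of jumps of the random walk up to time $S$ is Poisson with mean $2dS$. Therefore, on the torus and on $\Z^d$,
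\begin{equation}\label{cube}
\sum_y\ \sup_{t\leq S,\,x\in Q}p^n_t(x,y)=(1+o(1))\,\#Q .
\end{equation}

Drive $\tilde X$ and $Y$ by the same Brownian motions on $\{|x|_\infty<n/3\}$. Put $\ve=a^{-5/4}$, so that $F(a\pm3\ve)\sim F(a)$. We claim that
\begin{equation}\label{err}
E\Big(\sup_{[R,S]\times Q}|Y-h_n(s)-\tilde X|-3\ve\Big)^+=o(F(a)).
\end{equation}
The difference consists of three terms. Two of them are the heat flows of $\su(s)-h_n(s)$ and of $-\tilde X(0)$. Let $v$ be either flow. At time $R$ it is centred and sub-Gaussian with $\Sigma^2\leq Ca^{-5}$, by (\ref{sig}) or by direct computation. So $E(|v(R,y)|-\ve)^+\leq Ce^{-a^{5/2}/C}$. Since $(|v|-\ve)^+$ is a subsolution, (\ref{cube}) shows that the supremum over $[R,S]\times Q$ costs only a power of $a$. The third term is the difference of the two stochastic convolutions. It solves the heat equation on $\{|x|_\infty<n/3\}$ with zero initial value, so its expected supremum on $[0,S]\times Q$ is $O(e^{-n/C})$. This proves (\ref{err}).

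(i) Cut $[R,R+1]$ into intervals $I$ of length $\tau$. If $\su(s+\cdot,0)$ vanishes somewhere in $I$, evaluate (\ref{restart}) at its last zero there. Since $p^n_r(0,0)\geq e^{-2dr}$, we get
\begin{equation}\label{last}
\eta(s+I,0)\leq e^{2d\tau}\sup_{t\in I}\big(-Y(t,0)\big)^+ .
\end{equation}
By (\ref{pick}) and (\ref{err}), the mean is at most $e^{2d\tau}(\tau+o(1))F(a)$. Sum over $I$ and let $\tau\to0$.

(ii) By (\ref{restart}) and (\ref{cube}),
$$E\sup_{[R,S]\times Q}(-Y)^+\leq(1+o(1))\,\#Q\,\big(h_n(s+S)-h_n(s)\big).$$
Let $Z_i$ be the suprema of $(-\tilde X-a-3\ve)^+$ over the segments $[k,k+1-\tau]\times\{x\}$ contained in $[R,S]\times Q$, with $k$ an integer. By (\ref{pick}), $\sum EZ_i\sim(1-\tau)\,\#Q\,SF(a)$. Correlations between different segments are bounded away from $1$. Gaussian concentration, applied to the supremum of the average of the two processes, gives
$$E\min(Z_i,Z_j)\leq Ce^{-(1+c)a^2/2g}\qquad(i\neq j),$$
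with $c=c(\tau)>0$. The number of pairs is polynomial in $a$, and $\max Z_i\geq\sum Z_i-\sum_{i<j}\min(Z_i,Z_j)$. Now use (\ref{err}) and let $\tau\to0$.
\end{proof}

\begin{proposition}\label{ode}
As $s\to\infty$, uniformly in $s^{2/5}\leq n\leq\infty$,
$$\Theta(h_n(s))\sim s,\qquad h_n(s+1)-h_n(s)=O(1/s).$$
\end{proposition}

\begin{proof}
All levels $a$ used below are $O(\sqrt{\log s})$, so the condition $n\geq e^a$ holds. Fix $\ve>0$ and a large $a_0$. By Lemma \ref{rate}(ii), $h_n$ reaches $a_0$ by a time $s_0$ independent of $n$. Define
$$s_{k+1}=s_k+a_k^{11},\qquad a_{k+1}=a_k+(1-\ve)a_k^{11}F(a_k).$$
Apply Lemma \ref{rate}(ii) at the time when the continuous function $h_n$ first equals $a_k$. By induction, $h_n(s_k)\geq a_k$. Also $\Theta(a_k)\sim(1-\ve)s_k$ and $s_{k+1}\sim s_k$. Hence $\Theta(h_n(s))\geq(1-o(1))s$.

We can therefore apply Lemma \ref{rate}(i) at time $s-R$ with $a=\Theta^{-1}(s/2)$. It gives
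$$h_n(s+1)-h_n(s)\leq\frac C{s\sqrt{\log s}} .$$
At a fixed time, $h_n$ is bounded uniformly in $n$ by the argument for (\ref{last}). So $h_n(s)=O(\sqrt{\log s})$. Now apply Lemma \ref{rate}(i) again, with $a=h_n(s)-s^{-1/2}\leq h_n(s-R)$. Since $F(a)\sim F(h_n(s+1))$, we obtain $\Theta(h_n(s+1))-\Theta(h_n(s))\leq1+o(1)$. Summation completes the proof.
\end{proof}

Solving $\Theta(h_\infty(s))\sim s$ gives Theorem \ref{height} for $d\geq3$. The asymptotics of $a_n(t)$ in Theorem \ref{main3} follow in the same way.

\vskip 0.3cm
We return to the units of (\ref{scheme}). Put
$$b_n=\Theta^{-1}(n^2),\qquad\beta_n=n^{1-d/2}b_n/g,$$
and note that $\beta_n\to0$. Extend $W$ to negative times. For $c\in\R$ let $(u^{n,c},\eta^{n,c})$ be the solution started from $0$ at time $c$. We regard $d\eta^{n,c}$ as a measure on space-time.

\begin{lemma}\label{flat}
On $\{t>\max(c,0)\}\times\T$ we have, in probability,
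$$\beta_n(u^{n,c}-u^{n,0})\to\log\frac{t-c}t\ \text{ in }L^1_{\rm loc},\qquad\beta_n\,d\eta^{n,c}\to\frac{dt\,dx}{t-c}\ \text{ vaguely}.$$
\end{lemma}

\begin{proof}
Let $X^{n,c}$ be the stochastic convolution started at time $c$, and $v^{n,c}=u^{n,c}-X^{n,c}$. Pass to lattice units, with elapsed time $s=n^2(t-c)$. Then $v^{n,c}$ is the heat flow over a time $n$ of its value at time $s-n$, plus a nonnegative remainder. The first term has variance $O(n^{-1/2})$, by (\ref{sig}) and its analogue for $X^{n,c}$. The remainder has mean $h_n(s)-h_n(s-n)=O(1/n)$.

Moreover $\Theta(b+gz/b)/\Theta(b)\to e^z$ as $b\to\infty$. So Proposition \ref{ode} gives $b_n(h_n(s)-b_n)/g\to\log(t-c)$. In the original units this shows that
$$\beta_nv^{n,c}(t)-b_n^2/g\to\log(t-c)\quad\text{in }L^1(\Omega\times\T),$$
locally uniformly in $t>c$. Applying $\partial_t-\Delta_n$ gives the second claim. The first holds because $X^{n,c}-X^{n,0}$ has locally bounded variance for $t>\max(c,0)$.
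\end{proof}

Every subsequence has a further subsequence along which Lemma \ref{flat} holds almost surely for all rational $c$. Fix such a subsequence and such a sample point. By the occupation times formula, we may also assume that each $u^{n,c}(\cdot,x)$ spends zero time at $0$. The next statement is deterministic, so the drifts in it need not be adapted.

\begin{proposition}\label{hydro}
Let $f_n$ be $H_n$-valued with $|f_n|\leq\ve\leq1$, and suppose that $f_n\to f$ weakly. Let $\tilde u^n$ solve (\ref{scheme}) from $0$ with drift $f_n/\beta_n$. Then $z_n=\beta_n(\tilde u^n-u^{n,0})$ satisfies, for all $t>0$ and smooth $\vp$,
$$\limsup_n\Big|\la z_n(t),\vp\ra-\int_0^t\frac rt\la f(r),P_{t-r}\vp\ra\,dr\Big|\leq C_{t,\vp}\,\ve^2 .$$
\end{proposition}

\begin{proof}
We have $|z_n(t)|\leq\ve t$ by (\ref{contr}), and
$$dz_n=(\Delta_nz_n+f_n)\,dt+\beta_n(d\tilde\eta^n-d\eta^{n,0}).$$
Integrating over $\T$ shows that the measures $\beta_n\,d\tilde\eta^n$ are locally bounded on $\{t>0\}$. Hence $z_n(t)-P^n_\delta z_n(t-\delta)$ is $O(\delta)$ in $L^1_{\rm loc}$. For fixed $\delta$, the function $P^n_\delta z_n(t-\delta)$ has locally bounded variation in space-time, uniformly in $n$. Passing to a subsequence, we get $z_n\to z$ in $L^1_{\rm loc}$ and $\beta_n\,d\tilde\eta^n\to\tilde\eta$ vaguely, with
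$$\partial_tz=\Delta z+f+\tilde\eta-1/t .$$

We identify $\tilde\eta$ by comparison with the solutions $u^{n,c}$. Let $u,u'$ be $\tilde u^n$ and $u^{n,c}$, in either order, and $w=u-u'$. On $\{w<0\}$ we have $d\eta'=0$. A continuous function of finite variation satisfies $\one_{w=0}\,dw=0$. So on $\{w=0\}$ the measure $d\eta'-d\eta$ is absolutely continuous in time. There it is carried by the null set $\{u=u'=0\}$, and hence vanishes. Together with (\ref{kato}), this gives
$$d\eta'-d\eta\leq\one_{w>0}\,d\eta'\leq-dw^++\big(\Delta_nw^++\beta_n^{-1}\one_{w>0}\big)dt .$$
Multiply by $\beta_n$. On an open set where the limit of $\beta_nw$ is negative, the right side tends to $0$ as a distribution. Put $y^c(t)=\log((t-c)/t)$. On open subsets of $\{t>\max(c,0)\}\times\T$ we obtain
$$z>y^c\ \Longrightarrow\ \tilde\eta\leq t^{-1}e^{-y^c}dt\,dx,\qquad z<y^c\ \Longrightarrow\ \tilde\eta\geq t^{-1}e^{-y^c}dt\,dx .$$
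For fixed $t$, the values $y^c(t)$ with rational $c<t$ are dense in $\R$. Since $z$ is locally bounded, the first implication shows that $\tilde\eta$ has a locally bounded density. So $z$ is continuous. The two implications then give $\tilde\eta=t^{-1}e^{-z}dt\,dx$. Therefore
$$(\partial_t-\Delta)(tz)=tf+(e^{-z}-1+z),$$
and the last term is $O(\ve^2)$. The limiting measures have no atoms in time, so $\la z_n(t),\vp\ra\to\la z(t),\vp\ra$ for every $t>0$. Duhamel's formula finishes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main3}.}
First let $u_0=0$. Fix $t>0$ and a smooth $\vp\geq0$, and put $Z_n=\la u^n(t),\vp\ra$. This is a Lipschitz function of the noise. It is therefore almost surely G\^ateaux differentiable along the Cameron--Martin space, and its gradient is its Malliavin derivative \cite[Section 5.11]{B}. Write this derivative as $\sigma q_n$, where $q_n$ is an $H_n$-valued function on $[0,t]$. By (\ref{contr}), $0\leq q_n\leq\|\vp\|_\infty$. Put
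$$q(r)=\frac rtP_{t-r}\vp,\qquad f_n=\ve\,\mathrm{sign}(q_n-\Pi_nq)\,\one_{[0,t]},$$
and define $z_n$ as in Proposition \ref{hydro}. By Lemma \ref{comp}, $Z_n$ is convex in the drift for each sample point. Hence $\int_0^t\la q_n,f_n\ra\,dr\leq\la z_n(t),\vp\ra$, that is,
$$\ve\int_0^t\|q_n-\Pi_nq\|_1\,dr\leq\la z_n(t),\vp\ra-\int_0^t\la q,f_n\ra\,dr .$$
Apply Proposition \ref{hydro} along subsequences on which $f_n$ converges weakly. It shows that the upper limit of the right side is at most $C\ve^2$. Divide by $\ve$ and let $\ve\to0$. We conclude that $q_n\to q$ in $L^1([0,t]\times\T)$ in probability. These functions are uniformly bounded, so the Gaussian Poincar\'e inequality gives
$$\mathrm{Var}\Big(Z_n-\sqrt2\int_0^t\la q,dW\ra\Big)\leq2E\int_0^t\|q_n-q\|_2^2\,dr\to0 .$$
By linearity this holds for all smooth $\vp$. Also $Eu^n(t)=a_n(t)$, and $\mathrm{Var}\,Z_n\leq2t\|\vp\|_2^2$. Summing over the Fourier basis proves the theorem for $u_0=0$.

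For general $u_0$, put $\kappa_n=n^{1-d/2}\|u_0\|_\infty$ and $s=n^2t$. Choose $s_1$ with $h_n(s_1)\geq1$ for large $n$. By convexity in $a$, (\ref{jensen}) and Proposition \ref{ode},
$$\Psi_n(s,\kappa_n)-h_n(s)\leq\kappa_n\big(\Psi_n(s,1)-h_n(s)\big)\leq\kappa_n\big(h_n(s+s_1)-h_n(s)\big)\leq C\kappa_n/s .$$
Thus $u^n[\Pi_nu_0](t)-u^n[0](t)$ lies between $0$ and $\|u_0\|_\infty$ and has mean $O(n^{-2})$. It tends to $0$ in $L^2(\Omega\times\T)$, and the theorem follows. \hfill$\square$

\end{document}
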